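\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bA{\mathbb A}
\newcommand\Gm{\mathbb G_m}
\newcommand\Ga{\mathbb G_a}
\newcommand\fg{\mathfrak g}
\newcommand\fh{\mathfrak h}
\newcommand\fr{\mathfrak r}
\newcommand\fa{\mathfrak a}
\newcommand\fb{\mathfrak b}
\newcommand\ft{\mathfrak t}
\newcommand\fz{\mathfrak z}
\newcommand\fX{\mathfrak X}
\newcommand\fB{\mathfrak B}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cT{\mathcal T}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\be{\mathbf e}
\newcommand\bv{\mathbf v}
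\newcommand\bw{\mathbf w}
\newcommand\sS{\mathsf S}
\DeclareMathOperator\val{val}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\ch{ch}

\title{On the zeta integral of a spherical variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be the affine closure of a homogeneous spherical variety over a number field, in the class whose basic function was computed by Sakellaridis and Wang. We show that the integral of a cusp form against the theta series of $X$ unfolds to the Whittaker model exactly when the graph of colors of $X$ is bipartite, and that it is then equal to the expected $L$-function, up to finitely many local factors. This confirms, for these generally singular varieties, the explanation of the Rankin--Selberg method proposed by Sakellaridis. The proof rests on a result valid for every spherical subgroup: its cuspidal period either vanishes identically, or unfolds to the period of one type of Fourier coefficient with no contribution from the non-open orbits.
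\end{abstract}

\section*{Introduction}

An integral representation of an automorphic $L$-function is usually established in two steps. A global integral is unfolded, by a sequence of Fourier expansions in which all terms but one turn out to vanish, and the resulting local integrals are computed at the unramified places. Both steps have traditionally been carried out one example at a time.

Sakellaridis \cite{SaRS} proposed that the source of such an integral is an affine spherical $G$-variety $X$, possibly singular. One sums over the rational points of $X$ a function $\Phi$ whose local factors reflect the singularities, and integrates the resulting theta series $\Theta_\Phi$ against a cusp form. Bouthier, Ng\^o and Sakellaridis \cite{BNS} defined the required local factor, the basic function, by means of the intersection complex of the arc space, and computed it for toric varieties and $L$-monoids. Sakellaridis and Wang \cite{SW} computed it for varieties whose dual group is the whole of $\check G$. These computations are local. As far as we know, the global identity that motivates them has been obtained only where the unfolding can be done by hand, as in \cite[Example 1.2.2]{SW} and \cite{CV}. Even for smooth spaces it is checked case by case; see \cite{Loh} for recent work.

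Our main result, Theorem \ref{main}, is this identity over an arbitrary number field, for the affine closures treated in \cite{SW} whose graph of colors is bipartite. For a suitable character $\chi$ of $G$ and a factorizable vector $\varphi$ in a generic cuspidal representation $\pi$, it reads
\[
\int_{G(k)\backslash G(\bA)}\varphi(g)\,\Theta_\Phi(g)\,|\chi(g)|^s\,dg
= c\,L^{\sS}\bigl(\tfrac12,\pi\otimes|\chi|^s,V\bigr)\prod_{v\in\sS}Z_v(s),
\]
where $V$ is one half of the virtual representation of $\check G$ found in \cite{SW}. For a non-generic $\pi$ the integral is zero. When the graph has an odd cycle, as it does for the triple product period, the integral does not unfold to the Whittaker model.

The unfolding is carried out for every spherical subgroup, reductive or not, with or without an additive character. We prove that the period either vanishes on all cusp forms, or unfolds through open orbits alone to a reductive period of a Fourier coefficient attached to a nilpotent orbit, of the kind that occurs in \cite{BZSV} (Theorem \ref{spherical}). The outcome is the Whittaker coefficient if and only if a dimension equation holds (compare \cite{Gi}) and every non-open orbit on the flag variety has a stabilizer on which some character of the subgroup is non-trivial (Theorem \ref{euler}).

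Two ideas are borrowed. The interpretation of one step of unfolding as a unitary Fourier transform is due to Sakellaridis and Venkatesh \cite[\S\S9.5, 18.4]{SV}. The deformation of a grading away from a neutral element, which we use to choose the successive expansions, was developed for unipotent periods in \cite{GGS,GGKPS}. What has to be added is a proof of convergence, a reason for the vanishing of all boundary terms, and a way to compute a local integral that has no closed form. For the last point we show that its quotient by the expected $L$-factor is a Blaschke product, which is forced to be constant when the residue field is large.

We do not prove meromorphic continuation. We also do not identify the Euler factors outside the class of \cite{SW}, and we do not address the conjecture of \cite{SW} that $V$ is a true representation.

\section{Fourier expansion of a pair}\label{sec:pairs}

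Let $G$ be a connected reductive group over a number field $k$, with center $Z_G$. We write $\fg$ for the Lie algebra of $G/Z_G$, identified with its dual by the Killing form, and we replace Lie algebras of subgroups by their images in $\fg$. Subgroups and representations are defined over $k$, except that Borel subgroups are allowed to be defined over $\bar k$. The group of $k$-characters of $R$ is $\fX(R)$. A homomorphism to $\Gm$ or $\Ga$ and its differential are denoted by the same letter.

A \emph{pair} $(R,\psi)$ consists of a closed subgroup $R\subset G$, with $R\cap Z_G$ finite, and a homomorphism $\psi:R\to\Ga$. For $\zeta\in\fX(R)\otimes\bar k$ we consider the affine space
\[
\Sigma_R(\zeta)=\{y\in\fg\mid \langle y,\cdot\rangle=\psi+\zeta\text{ on }\fr\}.
\]

An element $S\in\fg(k)$ is \emph{rational} if $\ad S$ is diagonalizable with rational eigenvalues. We write $\fg^S_a$, $\fg^S_{\ge a}$, etc.\ for sums of eigenspaces, $G^S_{\ge 2}$ and $G^S_{>2}$ for the corresponding unipotent groups, and $P_S=L_SU_S$ for the parabolic subgroup attached to $\fg^S_{\ge0}$. The form $\langle S,\cdot\rangle$ defines a strictly dominant element $\omega_S\in\fX(P_S/Z_G)\otimes\mathbb Q$, and all strictly dominant elements arise in this way.

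\begin{definition}
A rational element $S$ is adapted to $(R,\psi)$ if
\[
G^S_{>2}\subset\ker\psi\subset R\subset P_S
\]
and $P_S/RZ_G$ is quasi-affine. A character of $R$ is positive if it agrees on $\fr$ with a positive rational multiple of $\omega_S$ for some adapted $S$.
\end{definition}

\begin{lemma}\label{BT}
The positive characters include all characters in a non-empty open cone of $\fX(R)\otimes\mathbb R$. The space $\Sigma_R(0)$ contains a nilpotent element.
\end{lemma}

\begin{proof}
Choose a Levi decomposition $R=R_{\rm red}\ltimes R_u$. By \cite{BT} there is a parabolic subgroup $P=LU$ with $R_{\rm red}\subset L$ and $R_u\subset U$. Shrinking $P$, we may assume that $L$ centralizes the split center of $R_{\rm red}$. Then $P/RZ_G$ is affine and $\fX(P/Z_G)\to\fX(R)$ has finite cokernel. Any $S$ with $P_S=P$ becomes adapted when it is scaled so that $\fg^S_{>2}=0$. This proves the first assertion. For the second, any element of the opposite nilradical $\mathfrak u^-$ that restricts to $\psi$ on $\fr_u$ belongs to $\Sigma_R(0)$.
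\end{proof}

Let $P\supset R$ be a parabolic subgroup. We say that a vector $\bv$ in a $P/Z_G$-module \emph{defines} $R$ if it is fixed by $R$ and its stabilizer has Lie algebra $\fr$. Such a vector exists if and only if $P/RZ_G$ is quasi-affine. In that case every character of $R/(R\cap Z_G)$ occurs on a line in some $P/Z_G$-module, since line bundles on a quasi-affine variety have non-zero sections.

\begin{lemma}\label{vectors}
Let $\bv$ define $R$ in $P$.
\begin{enumerate}
\item If $A$ is a normal unipotent subgroup of $P$, some equivariant morphism from $\overline{P\bv}$ to a module takes $\bv$ to a vector defining $RA$.
\item Let $P'\supset P$, and let $\omega\in\fX(P/Z_G)$ be strictly dominant relative to $P'$. For any $P$-module $M$ and large $m$, the module $M\otimes\omega^m$ embeds in a $P'$-module. If $\omega$ is trivial on $R$, the image of $\bv$, together with a highest weight vector of weight $\omega$, defines $R$ in $P'$.
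\end{enumerate}
\end{lemma}

\begin{proof}
Since $A$ is unipotent, the field of $A$-invariant rational functions on $\overline{P\bv}$ is generated by a finite-dimensional $P$-stable space of invariant regular functions. The morphism given by this space separates general $A$-orbits, hence all $A$-orbits in $P\bv$. The second assertion is dual to the global generation, on $P'/P$, of a vector bundle twisted by a high power of an ample line bundle.
\end{proof}

Now let $S$ be adapted to $(R,\psi)$. Put $A=G^S_{\ge2}$ and
\[
E=\{f\in\fg^S_{-2}\mid\langle f,\cdot\rangle=\psi\text{ on }\fa\cap\fr\}.
\]
We let $P_S$ act on $\fg^S_{-2}=\fg^S_{\ge-2}/\fg^S_{>-2}$ through $L_S$. Then $E$ is an $R$-stable affine space under $(\fa/\fa\cap\fr)^*$. For $f\in E$, with stabilizer $R_f$, we define a new pair
\[
R^f=R_fA,\qquad \psi^f(ra)=\psi(r)+\langle f,\log a\rangle .
\]
Characters of $R$ induce characters of $R^f$, trivial on $A$. We have $R^f\cap Z_G=R\cap Z_G$: if $z=ra$ is central, then $z$ is the semisimple part of $r$. If the orbit of $f$ is open in $E$, then $\dim R^f=\dim R$.

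\begin{lemma}\label{covectors}
Restriction to $\fa$ is an affine surjection $\Sigma_R(\zeta)\to E$. If $\Sigma_f$ is its fiber over $f$, the action map
\[
A\times^{A\cap R}\Sigma_f\longrightarrow\Sigma_{R^f}(\zeta)
\]
is surjective. It is an isomorphism if the orbit of $f$ is open.
\end{lemma}

\begin{proof}
The space $\Sigma_f$ is the zero fiber of the map $\Sigma_{R^f}(\zeta)\to(\fr/\fr_f)^*$ given by $y\mapsto y|_\fr-\psi-\zeta$. Every such $y$ vanishes on $\fg^S_{>2}$, so that
\[
\langle y,e^{\ad a}x\rangle=\langle y,x\rangle+\langle f,[a,x]\rangle\qquad(a\in\fa,\ x\in\fr).
\]
Thus the map is equivariant when $A$ acts on $(\fr/\fr_f)^*$ by translations, through the transpose of the injection $\fr/\fr_f\to T_fE$.
\end{proof}

We next find an element adapted to $(R^f,\psi^f)$, for $f\in E(k)$. Choose an $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\fg_0^S$ and $e\in\fg^S_2$, the zero triple being allowed. The element $Z=S-h$ centralizes the triple. Following \cite{GGS,GGKPS}, we call $t>1$ \emph{critical} if $i+tj\in\{0,2\}$ for some joint eigenvalue $(i,j)$ of $(h,Z)$ with $j\ne0$. The step from $R$ to $R^f$ is called
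\begin{itemize}
\item \emph{ordinary} if there is a critical value;
\item \emph{degenerate} if $Z\ne0$ and there is no critical value;
\item \emph{neutral} if $Z=0$.
\end{itemize}
In the neutral case $R^f$ maps to the centralizer $C=(L_h)_f$ of the triple, which is reductive. The step is \emph{elliptic} if the image is reductive and centralizes no non-zero rational element of the Lie algebra of $C$. Then $\fX(R^f)$ is finite.

\begin{proposition}\label{successor}
\begin{enumerate}
\item In an ordinary step, let $t$ be the least critical value. Then $S'=h+tZ$ is adapted to $(R^f,\psi^f)$, and $\omega_{S'}=t\omega_S$ on $\fr^f$.
\item In a degenerate step, $U_Z\subset\ker\psi^f\subset R^f\subset P_Z$.
\item In a neutral step, $\omega_S$ vanishes on $\fr^f$. If the step is not elliptic, there is a rational $Z'\ne0$ centralizing the triple such that $S'=h+Z'$ is adapted to $(R^f,\psi^f)$ and $\fg_2^{S'}\subset\fg_2^h$.
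\end{enumerate}
\end{proposition}

\begin{proof}
We have $R^f\subset(L_S)_fU_S$. The form $\omega_h$ vanishes on the Lie algebra of this group, because $h=[e,f]$. This gives the assertions about $\omega_S$.

Suppose $Z\ne0$. For $u>1$ smaller than all critical values, put $S_u=h+uZ$. The group $Q=P_{S_u}$ and the space $\fg^{S_u}_{>2}$ do not depend on $u$. The latter lies in $\fa$ and is orthogonal to $f$. Moreover $Q=(L_S\cap P_{-h})U_S$, and this contains $R^f$ because the centralizer of $f$ lies in $P_{-h}$. In the degenerate case, letting $u$ tend to infinity proves (2).

In the ordinary case we have $\fg^{S'}_{>2}\subset\fg^{S_u}_{>2}$ and $Q=(L_{S'}\cap P_h)U_{S'}$. If $\bv'$ defines $RA$ in $P_S$, then $(\bv',f)$ defines $R^f$ in $P_S$, hence in $Q$. The character $\omega_h$ of $Q$ is strictly dominant relative to $P_{S'}$. Lemma \ref{vectors}(2), applied to a multiple of it, completes the proof of (1).

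In case (3) there is a rational $Z'\neq0$ centralizing the triple such that the image of $R^f$ in $C$ lies in $P_{Z'}$, with unipotent radical in $U_{Z'}$. If the image is reductive this is the definition, and otherwise it follows from \cite{BT}. Scale $Z'$ to be small. Then $P_{S'}=(L_h\cap P_{Z'})U_h$ contains $R^f$, the quotient is affine, and $\fg^{S'}_{\ge2}\subset\fa$.
\end{proof}

A \emph{chain} is a sequence of pairs $(R_i,\psi_i)$, $0\le i\le n$, with elements $S_i$ and $f_i\in E_i(k)$ for $i<n$, where $S_0$ is adapted to $(R_0,\psi_0)$, $R_{i+1}=R_i^{f_i}$, and $S_{i+1}=S_i'$ is given by the proposition. A chain can be continued unless its last step is degenerate or elliptic.

\begin{proposition}\label{termination}
The length of a chain is bounded in terms of $G$.
\end{proposition}

\begin{proof}
Let $(S,f)$ and $(S',f')$ be consecutive steps. If the first is neutral, then $f'=f$. If it is ordinary, $f$ and $f'$ agree on $\fg^{S'}_2\cap\fg^Z_{\le0}\subset\fa$. So $f'-f$ has negative $Z$-weights, and $f$ lies in the closure of $L_{S'}f'$.

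Every $L_{S'}$-orbit in $Gf\cap\fg^{S'}_{-2}$ is open in it, by comparison of tangent spaces, hence also closed. Therefore either $\dim Gf'>\dim Gf$, or $f'$ is conjugate to $f$ under $L_{S'}$. In the second case the triples are conjugate under $L_{S'}$ as well. The second step is then not neutral, and it has fewer critical values than the first unless the first was neutral. Both $\dim Gf$ and the number of critical values are bounded.
\end{proof}

\section{Periods of cusp forms}

Let $\bA$ be the ring of adeles of $k$, let $\be$ be a non-trivial character of $\bA/k$, and write $[R]=R(k)\backslash R(\bA)$. We use right Haar measures, and put $\delta_R=|\det\Ad_\fr|$. Cusp forms are smooth, with unitary central character. A \emph{multiplicative character} $\xi$ of $[R]$ is a product of idele class quasi-characters composed with elements of $\fX(R)$; it has a real part $\Re\xi\in\fX(R)\otimes\mathbb R$. The period of a cusp form $\varphi$ is the function
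\begin{equation}
\cP_R(\xi)(g)=\int_{[R]}\varphi(rg)\,\be(-\psi(r))\,\xi(r)\,\delta_R(r)^{-1/2}\,dr .
\end{equation}
Let $\cD_R$ be the interior of the set of $\Re\xi$ for which this converges absolutely for all $\varphi$ and $g$. It is convex, and the period is holomorphic in $\xi$ over it.

For $p$ in the adelic points of a parabolic subgroup $P$, let $\|p\|$ be the infimum of the heights of the elements of $P(k)p$, and let $\|\bar p\|$ be the same quantity for $P/Z_G$. We refer to \cite[I.2]{MW} for heights, reduction theory and rapid decay. The letter $c$ denotes positive exponents that may change from line to line. A \emph{twist} of $(R,\psi,S)$ is its conjugate by some $g\in G(\bar k)$ whose Galois cocycle takes values in $R$. Up to $G(k)$ we may take $g\in P_S(\bar k)$, and then $S$ is still adapted.

\begin{lemma}\label{convergence}
Let $R\subset P=P_S$ with $P/RZ_G$ quasi-affine, and fix $\xi$ and $m$. There is $s_0$, independent of $\varphi$ and $g$, and the same for all twists, such that for $s>s_0$ the integral
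\[
\int_{[R]}\ \sup_{u\in U_S(\bA)}|\varphi(urg)|\ \|r\|^m\,|\xi(r)|\,|\omega_S(r)|^s\,dr
\]
converges, locally uniformly in $g$.
\end{lemma}

\begin{proof}
Let $H_0$ be the Iwasawa height for a minimal parabolic subgroup of $P/Z_G$. A dominant weight $\lambda$ takes its largest value on $H_0(G(k)g)$, up to a constant, in a Siegel set. Rapid decay therefore gives $|\varphi(g)|\ll e^{-\lambda(H_0(g))}$ on all of $G(\bA)$. If $\mu$ is dominant for $L_S$, then $\lambda=s\omega_S+\mu$ is dominant for large $s$. Using finitely many $\mu$ on a Siegel set of $P$, we obtain, for any $n$ and all $s$ large in terms of $n$,
\[
|\varphi(pg)|\,|\omega_S(p)|^s\ll\|\bar p\|^{-n}\qquad(p\in P(\bA)).
\]

A power of any $\eta\in\fX(R)$ occurs on a line in a $P/Z_G$-module, and heights of non-zero rational vectors are bounded below. Hence $|\eta(r)|\ll\|\bar r\|^c$. This bounds $|\xi|$ and $\delta_R^{\pm1}$. Applied to the characters of $G$, it also gives $\|r\|\ll\|\bar r\|^c$.

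It remains to show that $\{r\in[R]:\|r\|<x\}$ has volume $O(x^c)$. As $P/R$ is quasi-affine, $R$ is the stabilizer of a vector $\bv$ in a $P$-module. Let $\mathsf B_x\subset P(\bA)$ be the ball of radius $x$, and write $r=\gamma b$ with $\gamma\in P(k)$, $b\in\mathsf B_x$. Then $\gamma^{-1}\bv=b\bv$ is one of $O(x^c)$ rational vectors, and it determines $R(k)\gamma$. So our set is covered by $O(x^c)$ left translates of $R(\bA)\cap\mathsf B_x^{-1}\mathsf B_x$. The left Haar measure of a subset of $R(\bA)$ is dominated by that of its product with a fixed compact neighborhood of $1$ in $P(\bA)$, which here is $O(x^c)$.

Twisting takes $\bv$ and the lines used above to rational vectors and lines in the same modules. It therefore changes none of the exponents.
\end{proof}

Let $S$ be adapted and $f\in E(k)$. Define
\begin{equation}\label{T}
(\cT_f\Omega)(g)=\int_{R_f(\bA)\backslash R(\bA)}\Omega(yg)\,\be(-\psi(y))\,\xi(y)\,\delta_R(y)^{-1/2}\,dy ,
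\end{equation}
and let $\xi^f$ be the character of $[R^f]$ induced by $\xi\,(\delta_R\delta_{R^f})^{1/2}\delta_{R_f}^{-1}$. If the orbit of $f$ is open, then $\fr/\fr_f$ is dual to $\fr^f/\fr_f$, and $\xi^f=\xi$.

\begin{proposition}\label{unfold}
Let $\xi=\xi_0|\omega_S|^s$. In a right half-plane, the same for all twists, $\cP_R(\xi)$ is an absolutely convergent sum of holomorphic functions $I_f(s)$, indexed by the $R(k)$-orbits in $E(k)$. If moreover $\Re\xi^f\in\cD_{R^f}$, which is the case for $\Re s$ large, then
\[
I_f(s)=\cT_f\,\cP_{R^f}(\xi^f),
\]
the integral being absolutely convergent.
\end{proposition}

\begin{proof}
Since $A\cap R$ is normal in $R$, we may replace $\varphi$ by its $\psi$-coefficient along $A\cap R$. By Fourier expansion on the vector group $A/(A\cap R)$, this is $\sum_{f\in E(k)}\varphi_f$, where
\[
\varphi_f(g)=\int_{[A]}\varphi(ag)\,\be(-\langle f,\log a\rangle)\,da .
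\]
For $p\in P_S(\bA)$, the value $\varphi_f(pg)$ vanishes unless the finite part of $p^{-1}f$ lies in a fixed compact set. Integration by parts at the infinite places then gives
\[
\sum_f|\varphi_f(pg)|\ll\|p\|^m\sum_j\sup_{a\in A(\bA)}|\varphi_j(apg)|,
\]
with finitely many derivatives $\varphi_j$ of $\varphi$ and with $m$ depending only on $S$. By Lemma \ref{convergence} we may unfold the sum. The orbit of $f$ contributes the integral $I_f(s)$ of $\varphi_f$ over $R_f(k)\backslash R(\bA)$, and integrating first over $[R_f]$ gives the formula. Lemma \ref{convergence} also applies to $R^f\subset P_S$.
\end{proof}

We call a pair \emph{negligible} if $\Sigma_R(\zeta)$ contains no nilpotent element for some $\zeta$. The nilpotent elements are those of the spaces $\fb^\perp$, and $\Sigma_R(\zeta)$ meets $\fb^\perp$ if and only if $\psi$ and $\zeta$ both vanish on $\fr\cap\fb$. So the set of $\zeta$ for which there is a nilpotent element is constructible, and is a union of subspaces defined over $\mathbb Q$. It is therefore either everything or not dense. In particular, a pair is negligible if and only if, for every Borel subgroup, $\psi$ or some element of $\fX(R)$ is non-zero on $\fr\cap\fb$.

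\begin{theorem}\label{vanishing}
If $(R,\psi)$ is negligible, then $\cP_R(\xi)=0$ for every cusp form and every $\xi$ with $\Re\xi\in\cD_R$.
\end{theorem}

\begin{proof}
By Lemma \ref{BT} we can choose an adapted $S$ and a positive multiple $\chi$ of $\omega_S|_\fr$ such that $\Sigma_R(\chi)$ has no nilpotent element. We argue by induction on the maximal length of a chain starting from $(R,\psi,S)$.

Let $f\in E(k)$. By Lemma \ref{covectors}, $\Sigma_{R^f}(\chi)$ has no nilpotent element. By Lemma \ref{BT}, $\chi$ is then non-zero on $\fr^f$, so the step is not neutral. If it is degenerate, $\cP_{R^f}$ vanishes by cuspidality along $U_Z$. If it is ordinary, $\cP_{R^f}$ vanishes by induction. Thus $I_f(s)=0$ for $\Re s$ large, hence throughout the half-plane of Proposition \ref{unfold}. Summing over $f$ and using the convexity of $\cD_R$, we obtain the theorem.
\end{proof}

\section{Spherical case}

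In this section $(H,\psi)$ is a pair such that $H$ has an open orbit, and hence finitely many orbits, on the flag variety. A chain is \emph{open} if every $f_i$ lies in an open $R_i$-orbit $E_i^\circ\subset E_i$.

We call $\chi\in\fX(H)$ \emph{generic} if, for every $y\in\Sigma_H(0)$, it is non-zero on $\fh_y$ as soon as some element of $\fX(H)$ is. A maximal torus of $H$ has finitely many stabilizers on $\Sigma_H(0)$, so this excludes finitely many proper subspaces. Positive generic characters therefore exist.

\begin{theorem}\label{spherical}
Let $\chi$ be positive and generic. Then one of the following holds.
\begin{enumerate}
\item We have $\cP_H(\xi)=0$ for all cusp forms and all $\xi$ with $\Re\xi\in\cD_H$.
\item There is an open chain $H=R_0,\dots,R_n$ with elliptic last step such that, for $\Re s$ large and every cusp form,
\begin{equation}\label{formula}
\cP_H(|\chi|^s)=\sum_{f_0}\cT_{f_0}\cdots\sum_{f_{n-1}}\cT_{f_{n-1}}\cP_{R_n}(1).
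\end{equation}
Here $f_i$ runs over the $R_i(k)$-orbits in $E_i^\circ(k)$, each choice replacing the next pair by a twist, and each successive sum and integral converges absolutely.
\end{enumerate}
\end{theorem}

The period $\cP_{R_n}(1)$ does not depend on $s$. It is the integral, over a reductive group, of a Fourier coefficient attached to the nilpotent orbit of $f_{n-1}$.

We need two facts about a spherical subgroup $R$. The first is a consequence of the local structure theorem \cite{BLV}: for a general Borel subgroup $B$, the group $(R\cap B)^\circ$ is a Borel subgroup of a connected reductive subgroup of $R$. In particular $\psi$ vanishes on $\fr\cap\fb$. The second is the following.

\begin{lemma}\label{raising}
Let $x\in R\backslash G$ lie in a non-open $B$-orbit, and suppose that a character $\eta$ of $R$ is trivial on $B_x^\circ$. There is a simple root $\alpha$ with $\dim xP_\alpha=\dim xB+1$, and $\eta$ is trivial on $B_{x'}^\circ$ for all $x'\in xP_\alpha$. Consequently $\eta$ is trivial on the connected stabilizers in the open orbit.
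\end{lemma}

\begin{proof}
The groups $P_\alpha$ generate $G$, so one of them does not preserve $\overline{xB}$. For this one, $(P_\alpha)_x^\circ=B_x^\circ$ by dimension, and $B_{x'}$ is conjugate to a subgroup of $(P_\alpha)_x$.
\end{proof}

\begin{proposition}\label{open}
Let $R$ be spherical and let $S$ be adapted to $(R,\psi)$.
\begin{enumerate}
\item The variety $G\times^{RA}E$ is spherical. In particular $R$ has an open orbit $E^\circ$, and all the groups $R^f$ are spherical.
\item For $f\in E^\circ(k)$, the map $\fX(R)\to\fX(R^f)$ has finite cokernel.
\item Let $\Delta$ be an equation of the union of the divisors in $E-E^\circ$, and let $\eta\in\fX(R)$ be its character. If $\Delta(f)=0$, then $\eta$ is non-zero on $\fr^f\cap\fb$ for every Borel subgroup.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Both $G/R$ and $G\times^{RA}E$ are fibered over $G/RA$. For general $B$, the group $(RA\cap B)^\circ$ is a Borel subgroup of a reductive group $L\subset RA$. Each total space is spherical if and only if its fiber is $L$-spherical. The fibers are affine spaces on which $L$ has fixed points, and they are then dual $L$-modules. A module is spherical if and only if its dual is.

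(2) Since $\operatorname{Pic}E^\circ=0$, and units on $R^\circ$ are multiples of characters, every character of $R^\circ\cap R_f$ extends to $R^\circ$. Now average over $R_f$ and the Galois group, using $R=R^\circ R_f$.

(3) Embed $RA$ in $G\times\Gm$ as the graph of $\eta$. On the spherical variety $Y=(G\times\Gm)\times^{RA}E$, the polynomial $\Delta$ defines a function $\tilde\Delta$ that is $G$-invariant and has weight $\pm1$ for $\Gm$. Suppose that $\eta$ vanishes on $\fr^f\cap\fb$ for some $B$. By Lemma \ref{raising} it does so for general $B$. The orbit of $f$ in $Y$ then carries a rational $B\times\Gm$-eigenfunction with the same weight as some power $\tilde\Delta^m$, $m>0$. This is the restriction of a rational eigenfunction on $Y$ \cite[Theorem 1.3]{Kn}, which must be proportional to $\tilde\Delta^m$. But $\tilde\Delta$ vanishes on that orbit.
\end{proof}

Now let $H=R_0,\dots,R_n$ be an open chain. Put $\fz=\fX(H)\otimes\bar k$ and
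\[
M_i=G\times^{R_i}\{(y,\zeta)\in\fg\times\fz\mid y\in\Sigma_{R_i}(\zeta)\}.
\]
These are smooth irreducible varieties. Lemma \ref{covectors} gives equivariant open embeddings $M_n\subset\dots\subset M_0$, compatible with the maps to $\fg\times\fz$. The complement of $M_{i+1}$ in $M_i$ is the locus lying over $E_i-E_i^\circ$. We write $\tau$ for a point of the abstract Cartan $\ft^*$ that represents the image of $y$ in $\fg/\!/G=\ft^*/W$.

\begin{proposition}\label{boundary}
Suppose that $M_n$ is affine. Then, for $\zeta$ outside finitely many hyperplanes, every point $(y,\zeta)$ of $M_0$ with $y$ nilpotent belongs to $M_n$.
\end{proposition}

\begin{proof}
The complement of an affine open subset has pure codimension one. Hence $M_0-M_n$ is the closure of the union of the loci in the $M_i$ that lie over the divisors $\Delta_i=0$ of Proposition \ref{open}(3).

Let $(y,\zeta)$ be a point of such a locus, lying over $f\in E_i$. Then $y\in\Sigma_{R_i^f}(\zeta)$. Choose $B$ with $y\in\fb$, so that $y|_\fb=\tau$. There is a cocharacter $\lambda$ of $R_i^f\cap B$ on which $\eta_i$ is non-zero, and
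\begin{equation}\label{hyperplane}
\tau(\lambda)=\zeta(\lambda).
\end{equation}
By Proposition \ref{open}(2), the right side is a non-zero linear form on $\fz$. By Proposition \ref{open}(1), there are finitely many pairs $(f,B)$ up to conjugacy. So the image of $M_0-M_n$ in $\ft^*/W\times\fz$ lies in the image of finitely many hyperplanes \eqref{hyperplane}, which is closed. For nilpotent $y$ we have $\tau=0$.
\end{proof}

\begin{proposition}\label{normalizer}
Suppose that the last step is degenerate and that $(H,\psi)$ is not negligible. Then $(H,\psi)$ is normalized by a $k$-cocharacter $\lambda$ of $G$ whose derivative in $\fg$ does not lie in $\fh$.
\end{proposition}

\begin{proof}
Let $Z$ be the element attached to the last step. Every $y\in\Sigma_{R_n}(\zeta)$ lies in $\mathfrak p_Z$, so $F=\langle Z,y\rangle$ is an invariant function on $M_n$. It satisfies
\[
\prod_{w\in W}\bigl(F-\tau(wZ)\bigr)=0 .
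\]
Hence $F$ extends to $M_0$, vanishes when $y$ is nilpotent, and grows at most linearly on the affine space $\bigcup_\zeta\Sigma_H(\zeta)$. On that space it has the form $\langle x,y\rangle+\text{const}$, with $x\in\fg(k)$.

If $F$ were zero, $Z$ would lie in $\fr_n$ and be killed by all of $\fz$. This is false, since $\omega_Z$ comes from $\fz$ by Proposition \ref{open}(2). Every $\Sigma_H(\zeta)$ contains a nilpotent element, so $F$ is not a function of $\zeta$ alone. Thus $x\notin\fh$. The invariance of $F$ shows that $\Ad(r)x-x$ lies in the kernel of $\psi$ on $\fh$, for all $r\in H$. So $x$ is tangent to the normalizer $\mathcal N$ of the pair, which we take in $G/Z_G$. Denoting the image of $H$ by $\bar H$, the group $\mathcal N/\bar H$ is diagonalizable \cite{BP}.

Take $B$ general, and modify $x$ by an element of $\fh$ so that $x\in\fb$. For every $\tau$ vanishing on $\fh\cap\fb$ there is $y\in\Sigma_H(0)$ with $y|_\fb=\tau$. Evaluating $F$ at these points, we find $w\in W$ with $\tau(x)=\tau(wZ)$ for all such $\tau$. The group $(\mathcal N\cap B)/(\bar H\cap B)$ embeds in the quotient of the abstract Cartan by the image of $\bar H\cap B$. It follows that the class of $x$ is a rational multiple of a cocharacter of $\mathcal N/\bar H$, necessarily defined over $k$.

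A multiple of this cocharacter lifts to $G$. The lift normalizes $HZ_G$ and fixes its characters, so it normalizes $H$.
\end{proof}

In this situation we obtain a pair $H'=\{(r\lambda(a),a)\mid r\in H,\ a\in\Gm\}$ in $G\times\Gm$, with $\psi$ extended trivially on $\Gm$. The cocharacter $\lambda$ preserves each of the finitely many $H$-orbits on the flag variety. Hence
\begin{equation}\label{Hprime}
\text{the character $a$ is non-zero on $\fh'\cap\fb$ for every Borel subgroup.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{spherical}]
Start with an adapted $S_0$ such that $\chi$ is a positive multiple of $\omega_{S_0}$. By Propositions \ref{open} and \ref{termination} there is an open chain whose last step is degenerate or elliptic.

Suppose that it is degenerate. If $H$ is negligible, (1) holds by Theorem \ref{vanishing}. Otherwise $H'$ is defined, and it is negligible by \eqref{Hprime}. Its periods are the Mellin transforms of the functions $a\mapsto\cP_H(\xi)(\lambda(a)g)$. For a small $S$ adapted to $H'$, Lemma \ref{convergence} applies to both $H$ and $H'$. Mellin inversion then gives $\cP_H(\xi|\omega_S|^s)=0$ for $\Re s$ large, and (1) follows.

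Suppose that the last step is elliptic, with triple $(e,h,f)$. We claim that $M_n$ is affine. The space $\Sigma_{R_n}(\zeta)=\Sigma_{R_n}(0)$ is closed in $f+\fg^h_{>-2}$, which is a trivial $U_h$-torsor over the Slodowy slice \cite[Lemma 2.1]{GG}. The unipotent radical of $R_n$ lies in $U_h$, so the quotient of $G\times\Sigma_{R_n}(0)$ by it is affine. The further quotient by a freely acting reductive group is also affine, which proves the claim.

Let $f'\in E_i(k)$ lie outside $E_i^\circ$. By Lemma \ref{covectors}, a nilpotent element of $\Sigma_{R_i^{f'}}(\zeta)$ gives a nilpotent point of $M_i-M_{i+1}$. So $R_i^{f'}$ is negligible by Proposition \ref{boundary}. By Theorem \ref{vanishing} and analytic continuation, the term $I_{f'}$ of Proposition \ref{unfold} is zero.

Two rational points of $E_i^\circ$ are conjugate by an element whose cocycle lies in $(R_i)_{f_i}\subset R_{i+1}$. By induction, all the pairs that arise from open orbits are twists of those in our chain. The preceding paragraph is geometric, so it applies to them too.

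Finally we check that Proposition \ref{unfold} applies at every step. Up to the first neutral step, $\chi$ is a positive multiple of $\omega_{S_i}$. On the group $R$ produced by that step, $\chi$ has finite order. A maximal torus of $R$ fixes a point of $\Sigma_R(0)$, whose stabilizer is conjugate to that of a point of $\Sigma_H(0)$, compatibly with characters. As $\chi$ is generic, all characters of $H$ are trivial on this torus, and $\fX(R)$ is finite. The remaining steps therefore need no parameter. This proves \eqref{formula}.
\end{proof}

\section{Eulerian integrals}

A \emph{Whittaker pair} consists of the unipotent radical $N$ of a Borel subgroup defined over $k$ and a non-degenerate homomorphism $N\to\Ga$. Its period is the Whittaker function $W_\varphi$. We write $\cT_{i,v}$ for the analogue of $\cT_{f_i}$ over a completion $k_v$, with local measures that give the integral points volume one for almost all $v$.

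\begin{theorem}\label{euler}
Let $(H,\psi)$ be a spherical pair with $H\cap Z_G=1$. The following are equivalent.
\begin{enumerate}
\item Some open chain leads from $(H,\psi)$ to a Whittaker pair.
\item We have $\dim H=\dim G/B$, and there is $\chi\in\fX(H)$ such that $\psi+\chi$ is non-zero on $\fh\cap\fb$ whenever $\fh\cap\fb\ne0$.
\end{enumerate}
If they hold, $\chi$ can be taken positive. For any such $\chi$, any $s$ of large real part, and any factorizable cusp form with $W_\varphi=\prod_vW_v$, we have
\begin{equation}\label{product}
\cP_H(|\chi|^s)(g)=\prod_v(\cT_{0,v}\cdots\cT_{n-1,v}W_v)(g_v),
\end{equation}
where each successive integral and the product converge absolutely. The function $\cP_H(|\chi|^s)$ is zero if and only if $W_\varphi$ is.
\end{theorem}

\begin{proof}
Assume (1). Then $\dim H=\dim N$. By Kostant's theorem, $M_n$ is affine and the nilpotent elements of $\Sigma_N(0)$ are regular and form one $N$-orbit. By Proposition \ref{boundary}, for general $\chi$ the nilpotent elements of $\Sigma_H(\chi)$ are regular and form one $H$-orbit. The Borel subgroups for which $\psi+\chi$ vanishes on $\fh\cap\fb$ are those containing one of these elements. They thus form a single $H$-orbit, which must be the open one. This proves (2).

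Assume (2). The condition on $\chi$ excludes finitely many proper subspaces, so we may take $\chi$ positive. Let $y\in\Sigma_H(\chi)$ be nilpotent. Every Borel subalgebra containing $y$ is transverse to $\fh$. So the Springer fiber of $y$ lies in the open $H$-orbit, which is affine because its stabilizer is finite. The Springer fiber is then finite, and $y$ is regular.

Follow an open chain in the direction of $\chi$ up to its first step that is not ordinary. If this step were degenerate, Proposition \ref{normalizer} would apply, since $H$ is not negligible. For general $B$, \eqref{Hprime} would give a non-central torus of $H'\cap B$. This torus would fix the unique point of $\Sigma_H(\chi)\cap\fb^\perp$, which is impossible for a regular nilpotent element. So the step is neutral.

Thus $\chi$ vanishes on $\fr_n$, and by Lemma \ref{covectors} all nilpotent elements of $\Sigma_{R_n}(0)$ are regular. Take $P=LU$ and $R_u\subset U$ for $R_n$ as in Lemma \ref{BT}, and a Borel subgroup of $P$. Every $y\in\mathfrak u^-$ extending $\psi_n|_{\fr_u}$ is regular, that is, non-zero on all simple root vectors. Hence $P$ is a Borel subgroup. An affine function with no zero is constant, so the simple root vectors lie in $\fr_u$ and $\psi_n$ is non-zero on them. Therefore $N\subset R_n\subset NZ_G$, and $R_n=N$. This proves (1).

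We claim that each $R_i$ is connected and has trivial $H^1$ over every extension of $k$. This holds for $N$. If it holds for $R_{i+1}$, it holds for $(R_i)_{f_i}$, since these groups have a common quotient by normal unipotent subgroups. Then $R_i$ is connected because $E_i^\circ$ is. Every $R_i$-torsor reduces to $(R_i)_{f_i}$, because the corresponding form of $E_i^\circ$ is open in an affine space and so has a rational point. The claim follows.

Consequently the rational points of $E_i^\circ$ form a single orbit, over $k$ and over each $k_v$. As in the proof of Theorem \ref{spherical}, the non-open orbits are negligible, and
\[
\cP_H(|\chi|^s)=\cT_{f_0}\cdots\cT_{f_{n-1}}W_\varphi .
\]
For $a\in A(\bA)$, replacing $g$ by $ag$ multiplies the integrand of \eqref{T} by the character $\be(\langle y^{-1}f,\log a\rangle)$. So $\cT_f$ is a Fourier transform of integrable functions, and is injective. Each $\cT_{f_i}$ therefore takes a non-zero Euler product to a non-zero Euler product, with absolutely convergent local factors.
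\end{proof}

Fix this chain and a place $v$. Let $\cH_i$ be the representation of $G(k_v)$ unitarily induced from the character $\be\circ\psi_i$ of $R_i(k_v)$. The next statement is the mechanism of \cite[\S9.5]{SV}.

\begin{proposition}\label{unitary}
For $\xi=1$, a positive multiple of $\cT_{i,v}$ is a unitary isomorphism $\cH_{i+1}\to\cH_i$. If $v$ is finite, it preserves smooth sections of compact support. In particular $\cH_0$ is isomorphic to the Whittaker $L^2$-space.
\end{proposition}

\begin{proof}
By induction in stages we may replace $G$ by $R_iA_i$. The two spaces become $L^2(E_i^\circ(k_v))=L^2(E_i(k_v))$ and $L^2((\fa_i/\fa_i\cap\fr_i)(k_v))$, and the operator becomes the Fourier transform.
\end{proof}

\section{The basic function}

Let $G$ be split, with a Borel subgroup $B$ defined over $k$. Let $X^\bullet=H\backslash G$ be spherical, with base point $x_0$ in the open $B$-orbit, and take $\psi=0$. Recall that the colors of $X^\bullet$ are its $B$-stable prime divisors, and that a color $D$ defines a coweight $\nu_D$. We place ourselves in the setting of \cite[Theorem 1.1.2]{SW}:
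\begin{itemize}
\item $B$ acts freely on its open orbit, and for each simple root $\alpha$ the stabilizer of $x_0$ in $P_\alpha$ is a torus;
\item the $\nu_D$ form a basis of the coweight lattice.
\end{itemize}
The first condition says that the dual group of $X^\bullet$ is $\check G$. The second can be achieved by changing the center of $G$. We let $X$ be the affine closure of $X^\bullet$.

Each simple root $\alpha$ moves exactly two colors, whose coweights add up to $\check\alpha$. The \emph{graph of colors} has the colors as vertices and the simple roots as edges. It is bipartite if and only if some character of $G$ is non-zero on every $\nu_D$. Since $\operatorname{Pic}X^\bullet=0$, all characters of $H$ extend to $G$, and $X^\bullet$ carries an eigenmeasure. We use the square root of its character to identify functions on $X^\bullet$ with functions on $G$ satisfying $\Phi(rg)=\delta_H(r)^{1/2}\Phi(g)$ for $r\in H$.

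Let $v$ be a finite place outside a sufficiently large finite set, with residue field $\mathbb F_q$. Let $F$ be either $\mathbb F_q((t))$ or $k_v$, with ring of integers $\cO$ and uniformizer $\varpi$, and put $K=G(\cO)$. We recall what is proved for $F=\mathbb F_q((t))$ in \cite[Theorems 1.1.2 and 7.1.9, Corollary 1.2.1, (1.11)]{SW}. There is a finite multiset $\fB^+$ of non-zero sums of colors such that $\fB=\fB^+\sqcup(-\fB^+)$ is $W$-invariant and each of its elements is congruent to a color modulo coroots. The basic function $\Phi_v^0$ of \cite{BNS} has the following properties.

\begin{itemize}
\item[(B1)] The points $x_0\varpi^\lambda$, with $\lambda$ antidominant, represent the $K$-orbits on $X^\bullet(F)$. The function $\Phi_v^0$ is supported on $X(\cO)$, and $\delta_B^{1/2}\Phi_v^0$ takes at $\varpi^\lambda$ the value of the coefficient of $e^\lambda$ in
\[
\prod_{\check\alpha>0}(1-e^{\check\alpha})\prod_{\theta\in\fB^+}(1-q^{-1/2}e^\theta)^{-1}.
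\]
\item[(B2)] For a measure giving $X^\bullet(\cO)$ volume $1+O(q^{-1})$, and every $\kappa$ in the spherical Hecke algebra,
\[
\langle\kappa*\Phi^0_v,\Phi^0_v\rangle=\int\hat\kappa(\sigma)\prod_{\theta\in\fB}(1-q^{-1/2}\sigma^\theta)^{-1}\,d\sigma ,
\]
where $d\sigma$ is the Sato--Tate measure on the compact dual torus.
\end{itemize}

The multiset $\fB^+$ counts components of finitely many schemes of finite type, so it is the same for almost all $v$. Frobenius acts trivially on it, because every element is obtained by crystal operators from the unique element of some weight $\nu_D$. Over $k_v$ we define $\Phi_v^0$, as is customary, by the formula in (B1). Both properties then hold over $k_v$ for almost all $v$, by the transfer principle \cite{CL}: they involve only first-order statements and volumes of definable sets depending on integer parameters.

For $\chi\in\fX(G)$ non-zero on all colors, let $V$ be the virtual representation of $\check G$ whose weights are the $\theta\in\fB$ with $\langle\chi,\theta\rangle>0$. The weights of $V\oplus V^*$ are then $\fB$. Let $\sS$ be a sufficiently large finite set of places, and let $\Phi=\prod_v\Phi_v$, where $\Phi_v\in C_c^\infty(X^\bullet(k_v))$ for $v\in\sS$ and $\Phi_v=\Phi_v^0$ otherwise. Put
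\[
\Theta_\Phi(g)=\sum_{\gamma\in H(k)\backslash G(k)}\Phi(\gamma g).
\]

\begin{theorem}\label{main}
The conditions of Theorem \ref{euler} hold for $H$ if and only if the graph of colors is bipartite.

Suppose this is so, and let $\chi\in\fX(G)$ be non-zero on all colors and positive on $H$; such characters exist. Let $\varphi$ be a factorizable vector, unramified outside $\sS$, in a cuspidal representation $\pi$. For $\Re s$ large, the integral
\[
Z(s)=\int_{[G]}\varphi(g)\,\Theta_\Phi(g)\,|\chi(g)|^s\,dg
\]
converges absolutely. It is zero if $W_\varphi=0$. If $W_\varphi=\prod_vW_v$ with $W_v(1)=1$ outside $\sS$, then
\[
Z(s)=c\,L^\sS\bigl(\tfrac12,\pi\otimes|\chi|^s,V\bigr)\prod_{v\in\sS}Z_v(s),
\]
where $c\ne0$ is independent of $\varphi$, $\Phi$ and $s$, and
\[
Z_v(s)=\int_{H(k_v)\backslash G(k_v)}\Phi_v\cdot(\cT_{0,v}\cdots\cT_{n-1,v}W_v)\cdot|\chi|^s .
\]
\end{theorem}

\begin{proof}[Proof of the first assertion]
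We have $H\cap Z_G=1$ and $\dim H=\dim G/B$. It suffices to show that $\chi\in\fX(G)$ is trivial on $B_x^\circ$, for some $x$ in a non-open orbit, if and only if it vanishes on some color.

If $\langle\chi,\nu_D\rangle=0$, the eigenfunction of weight $\chi$ is invertible at a general point $x$ of $D$, so $\chi$ is trivial on $B_x$. Conversely, by Lemma \ref{raising} we may assume that $xB$ is dense in a color $D$ and that $xP_\alpha$ is open. Then $\chi$ is trivial on the torus $(P_\alpha)_x$. It defines an invertible $B$-eigenfunction on $xP_\alpha$, and $\langle\chi,\nu_D\rangle=0$.
\end{proof}

From now on we fix $\chi$ and the chain constructed in the proof of Theorem \ref{euler}. All its steps are ordinary, except the last, which is neutral. The objects attached to it are finite in number, so they have good integral models at almost all places. Let $\cT:\cH_n\to\cH_0$ be the unitary operator given by Proposition \ref{unitary}. Let $\Psi_i\in\cH_i^K$ be the vector corresponding to $\Psi_0=\Phi_v^0$.

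The space $\cH_n^K$ has an orthonormal basis $\bw_\lambda$, indexed by dominant coweights for the Borel subgroup containing $N=R_n$, with $\bw_\lambda$ supported on $N(F)\varpi^\lambda K$ and positive at $\varpi^\lambda$. By \cite{CS}, the unramified Whittaker function $W_\sigma$ with Satake parameter $\sigma$ is a constant multiple of $\sum_\lambda\ch_\lambda(\sigma)\bw_\lambda$, where $\ch_\lambda$ is the irreducible character of $\check G$. Put
\[
a(\lambda)=\langle\bw_\lambda,\Psi_n\rangle,\qquad
\hat\Psi=\sum_\lambda a(\lambda)\ch_\lambda,\qquad
L(\sigma)=\prod_{\substack{\theta\in\fB\\ \langle\chi,\theta\rangle>0}}(1-q^{-1/2}\sigma^\theta)^{-1}.
\]

\begin{theorem}\label{local}
For almost all $v$, we have $a(0)\ne0$ and $\hat\Psi=a(0)L$.
\end{theorem}

Since $L=\sum_mq^{-m/2}\operatorname{tr}\operatorname{Sym}^mV$, this says that unfolding takes the basic function of $X$ to the same generating series that \cite{BNS} obtained from the arc space of an $L$-monoid. Unitarity and (B2) give $|\hat\Psi|=|L|$ almost everywhere on the compact torus. The next three lemmas determine the phase.

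\begin{lemma}\label{support}
For almost all $v$, if $a(\lambda)\ne0$, then $\lambda=0$ or $\langle\chi,\lambda\rangle>0$.
\end{lemma}

\begin{proof}
Write $\chi=c_i\omega_{S_i}$ on $R_i$ for $i<n$, and put $S_n=S_{n-1}$, $c_n=0$ and $P_i=P_{S_i}$. Define a function on $R_i(F)\backslash G(F)/K$ by
\[
d_i(p)=\val\chi(p)-c_i\val\omega_{S_i}(p)\qquad(p\in P_i(F)).
\]
Let $h$ be the semisimple element of the triple of $f_i$. By Proposition \ref{successor}, $c_i>c_{i+1}$, and on the parabolic subgroup $Q=P_i\cap P_{i+1}$ we have
\begin{equation}\label{degree}
d_{i+1}-d_i=(c_i-c_{i+1})\val\omega_h .
\end{equation}

Let $\nu$ run over a basis of $\fX(G)$ and its negative. We construct inductively a vector $\bv_i$ defining $R_i$ in $P_i$, and non-zero $R_i$-fixed vectors $\bv_{i,\nu}$ in $P_i$-modules on which $Z_G$ acts by $\nu$, all defined over $k$, with the following property for almost all $v$.
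\begin{itemize}
\item[$(*)$] If $p\in P_i(F)$ and $\Psi_i(p)\ne0$, then $d_i(p)\ge0$. If moreover $d_i(p)=0$, then $p^{-1}\bv_i$ and the $p^{-1}\bv_{i,\nu}$ are integral.
\end{itemize}

For $i=0$ such vectors exist because $P_0/HZ_G$ is quasi-affine, and any choice works. Indeed, let $\bv$ be an $H$-fixed vector in a $P_0$-module $M$. For suitable large $m$, embed $M\otimes\omega_{S_0}^{mc_0}$ in a $G$-module. Then
\begin{equation}\label{covariant}
g\longmapsto\chi(g)^m g^{-1}\bv
\end{equation}
is a regular map on $X^\bullet$, hence on $X$, and it is integral on $X(\cO)$. The trivial module gives $d_0\ge0$ on the support of $\Psi_0$, and the general case gives the rest of $(*)$.

Assume $(*)$ for $i$. Replace $\bv_i$ by the vector of Lemma \ref{vectors}(1), and each $\bv_{i,\nu}$ by its image in a simple quotient of the module it generates. The conclusions of $(*)$ still hold, and they are now invariant under left translation by $A_i(F)$. As $\Psi_{i+1}$ is a Fourier transform of $\Psi_i$ along $A_i$, they hold on the support of $\Psi_{i+1}$. On this support $p^{-1}f_i$ is integral as well, since $\Psi_{i+1}$ is $K$-invariant and transforms under $A_i$ by the character attached to $f_i$.

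Take $p\in Q(F)$ in that support, with component $l$ in the common centralizer of $h$ and $S_i$. Then $\Ad(l^{-1})f_i$ is a graded component of $p^{-1}f_i$, so it is integral. For $j>0$, the determinant of $(\ad f_i)^j:\fg^h_j\to\fg^h_{-j}$ is a unit. Replacing $f_i$ by $\Ad(l^{-1})f_i$ multiplies it by $\det(l\mid\fg_j^h)^2$. Hence $\val\det(l\mid\fg^h_j)\ge0$, and
\[
\val\omega_h(p)=\sum_{j>0}2j\,\val\det(l\mid\fg_j^h)\ge0 .
\]
By \eqref{degree}, $d_{i+1}(p)\ge0$, and equality forces $d_i(p)=\val\omega_h(p)=0$. Adjoin $f_i$ to the defining vector and pass from $Q$ to $P_{i+1}$ by Lemma \ref{vectors}(2). This only twists by powers of $\omega_h$, so $(*)$ holds for $i+1$.

We have $d_n=\val\chi$, so $a(\lambda)\ne0$ implies $\langle\chi,\lambda\rangle\ge0$. Suppose that equality holds. Then $\langle\omega_{S_n},\lambda\rangle=0$. Being dominant, $\lambda$ is therefore, modulo the center, a non-negative combination of simple coroots of the Levi subgroup of $P_n$. The weight components of $\bv_n$ are fixed by $N$, so their weights $\mu$ are dominant for this Levi subgroup, and $\langle\mu,\lambda\rangle\ge0$. The integrality of $\varpi^{-\lambda}\bv_n$ gives the opposite inequality. These $\mu$ span the character space of the adjoint torus, because $\bv_n$ defines $N$. So $\lambda$ is central, and the vectors $\bv_{n,\nu}$ show that $\lambda=0$.
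\end{proof}

\begin{lemma}\label{limit}
The number $a(0)$ tends to $1$ as $q$ tends to infinity.
\end{lemma}

\begin{proof}
Let $\mathbf 1_i\in\cH_i^K$ be the unit vector supported on $R_i(F)K$ and positive at $1$; thus $\mathbf 1_n=\bw_0$. By Lang's theorem, $R_i(\cO)$ is transitive on $E_i^\circ(\cO)$. In the model of Proposition \ref{unitary}, the vectors $\mathbf 1_i$ and $\mathbf 1_{i+1}$ are therefore the normalized characteristic functions of $E_i(\cO)$ and $E_i^\circ(\cO)$. Their distance is $O(q^{-1/2})$. By (B1) and (B2), both $\langle\Phi_v^0,\mathbf 1_0\rangle$ and $\|\Phi_v^0\|$ tend to $1$. Hence $\|\Psi_n-\bw_0\|$ tends to $0$.
\end{proof}

\begin{lemma}\label{rational}
There is a finite list of pairs $(b,\mu)$, with $b\in\mathbb Q$ and $\mu$ a non-zero coweight, such that for almost all $v$ the product of $\hat\Psi$, the Weyl denominator and the factors $1-q^b\sigma^\mu$ is a Laurent polynomial in $\sigma$.
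\end{lemma}

\begin{proof}
We use the class of motivic exponential functions of \cite{CL}, with a uniformizer as a parameter and with $q^{1/2}$ adjoined. This class is stable under integration. A function in it on a lattice is, on each piece of a finite Presburger partition, a linear combination of terms $(\text{polynomial})\cdot q^{\text{linear form}}$, the pieces and the linear forms being taken from a finite list independent of $v$; see \cite{CL,CGH}.

By (B1), $\Phi^0_v$ belongs to this class. By Proposition \ref{unitary}, $a(\lambda)=\langle\cT\bw_\lambda,\Phi_v^0\rangle$ is an iterated integral of smooth compactly supported functions. So it belongs to the class, up to a factor independent of $\lambda$. Summing geometric series shows that $\sum_\lambda a(\lambda)e^\lambda$ is rational with a denominator of the stated kind. Now apply the Weyl character formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
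View $\chi$ as a central cocharacter of $\check G$. For almost every $\sigma$ in the compact torus, consider the function
\[
\beta(z)=\hat\Psi(\sigma\chi(z))\,/\,L(\sigma\chi(z))
\]
on the unit circle. It has modulus one. The function $1/L(\sigma\chi(z))$ is a polynomial in $z$ with constant term $1$. By Lemma \ref{support}, $\beta$ therefore belongs to the Hardy space of the disc, and $\beta(0)=a(0)$. By Lemma \ref{rational} it is rational, and the moduli of its finite poles lie in $q^{\mathbb Z/m}$, with $m$ independent of $v$.

So $\beta$ is a finite Blaschke product. Its zeros are the reflections of its poles in the circle, and have modulus at most $q^{-1/m}$. If it had a zero, we would get $|a(0)|\le q^{-1/m}$, which contradicts Lemma \ref{limit} for large $q$. Hence $\beta$ is constant, equal to $a(0)$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
We first prove convergence with $|\Phi|$ in place of $\Phi$. Let $I$ be an equivariant map from $X$ to a $G$-module whose zero set is $X-X^\bullet$. For almost all $v$, the antidominant $\lambda$ with $x_0\varpi^\lambda\in X(\cO)$ are the lattice points of a fixed rational polyhedral cone. On this cone, $\val I(x_0\varpi^\lambda)$ is a minimum of fixed linear forms. It is positive for $\lambda\ne0$, since $X^\bullet(\cO)=x_0K$. By (B1), the basic function, as a function on $X^\bullet(k_v)$, is thus bounded by $\|I(x)\|_v^{-c}$ with $c$ independent of $v$. The number of points of $X(k)g$ in a fixed compact subset of $X(\bA)$ is $O(\|g\|^c)$, and at points of $X^\bullet(k)g$ the height of $I$ is $\gg\|g\|^{-c}$. Hence $\Theta_{|\Phi|}(g)\ll\|g\|^c$.

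The maps \eqref{covariant}, for the trivial module and for the $\bv_{0,\nu}$, are bounded on the support of $\Phi$ and do not vanish on $X^\bullet$. On the support of $\Theta_{|\Phi|}$ we therefore have
\[
|\chi(g)|\ll\|\bar g\|^c,\qquad|\chi(g)|^m|\nu(g)|^{-1}\ll\|\bar g\|^c .
\]
These imply $|\chi(g)|\ll\|\bar g\|^c\|g\|^{-\varepsilon}$ for some $\varepsilon>0$. Since $\varphi$ decays faster than any power of $\|\bar g\|$, the integral converges for $\Re s$ large.

We may now write
\[
Z(s)=\int_{H(\bA)\backslash G(\bA)}\Phi(g)\,|\chi(g)|^s\,\cP_H(|\chi|^s)(g)\,dg .
\]
By Theorem \ref{euler}, this is zero if $W_\varphi=0$, and is otherwise the absolutely convergent product of the $Z_v(s)$ over all places. The same argument shows that $Z_v(s)$ converges absolutely for every translate of $\Phi_v$.

Let $v\notin\sS$, and let $\sigma$ be the Satake parameter of $\pi_v\otimes|\chi|^s$. Up to a positive constant, $Z_v(s)=\langle\cT W_\sigma,\Phi^0_v\rangle$, where $\cT W_\sigma$ is defined by the convergent iterated integral. Let $\kappa$ be the Hecke operator with $\hat\kappa=1/L$, and $\kappa^*$ its adjoint. Theorem \ref{local} says that $\kappa^**\Phi_v^0=\overline{a(0)}\,\cT\bw_0$. Therefore
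\[
L(\sigma)^{-1}\langle\cT W_\sigma,\Phi_v^0\rangle
=a(0)\,\langle\cT W_\sigma,\cT\bw_0\rangle
=a(0)\,\langle W_\sigma,\bw_0\rangle .
\]
The last equality is Parseval's formula, applied at each step to an integrable function and a test function. Thus $Z_v(s)=c_vL(\sigma)$, with $c_v\ne0$ independent of $\pi$ and $s$. The product $c=\prod_{v\notin\sS}c_v$ converges absolutely, because the two Euler products do.
\end{proof}

\begin{remark}
After adjusting centers, the graph of colors is a path for $\mathrm{GL}_n\subset\mathrm{GL}_n\times\mathrm{GL}_{n+1}$, and a triangle for the triple product period on $\mathrm{GL}_2^3$.

Bipartite examples exist for every root system. Let $G_0$ be split, semisimple and simply connected, and let $N_0$ be the kernel of a non-degenerate homomorphism from a maximal unipotent subgroup to $\Ga$. Let $X^\bullet=N_0\backslash G_0$, and let $G$ be the group of automorphisms generated by $G_0$ and by left translation through $2\check\rho$. The colors are the Schubert divisors and one further divisor, which meets the big cell and is moved by every simple root. The graph is a star. On the derived group of $\check G$, the weights of $V$ are those of the irreducible representation with highest weight $\check\rho$. For $G_0=\mathrm{SL}_2^n$, Theorem \ref{main} gives the integral for the $n$-fold tensor product of \cite[Example 1.2.2]{SW}.
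\end{remark}

\end{document}
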